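\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\leak}{leak}
\DeclareMathOperator{\esc}{esc}
\DeclareMathOperator{\hit}{hit}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\Otil}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Cover}{\textnormal{\textsc{Cover}}}
\newcommand{\Escape}{\textnormal{\textsc{Escape}}}

\title{Approximating Long Random Walks in $\Otil(\log n\cdot\log\log\kappa)$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
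\maketitle

\begin{abstract}
We approximate the stationary distribution of an $n$-vertex $\kappa$-conditioned
directed graph to relative error $\eps$ in deterministic space
$\Otil(\log n)\cdot\log\log(n\kappa/\eps)$, for all $\kappa,1/\eps\le2^n$.
The same bound, with $t$ in place of $\kappa$, holds for approximating $t$-step
walk probabilities to additive error $\eps$ in an arbitrary directed graph.
For quasi-polynomial parameters the space is $O(\log n\,(\log\log n)^4)$.

Yang obtained $\Otil(\log n+\log^2\kappa)$ space for the stationary distribution
when $\kappa\le n$. OpenAI's proof of $\mathsf L=\mathsf{BPL}$ and classical linear
algebra give $O(\min\{\log(n\kappa/\eps),\log^2n\})$. We use OpenAI's algorithm as
a subroutine and reduce the dependence on $\kappa$ from logarithmic to doubly
logarithmic.
\end{abstract}

\section{Introduction}\label{sec:intro}

The space needed to estimate a random walk on $n$ vertices depends on the length
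of the walk. For polynomial lengths, a recent preprint of OpenAI~\cite{Ope26}
achieves $O(\log n)$ space and concludes that $\mathsf L=\mathsf{BPL}$. Walks of
exponential length decide directed reachability, where the best bound is
Savitch's $O(\log^2n)$~\cite{Sav70}. Between these extremes, padding the
logarithmic-space algorithm gives $O(\log(nt))$ space for length $t$. This
reaches $\log^2n$ already at $t=n^{\log n}$.

We show that nearly logarithmic space suffices for every quasi-polynomial length.
Our first result concerns the following class of Yang~\cite{Yan26}, which we state
for row-stochastic matrices.

\begin{definition}[$\kappa$-conditioned graph]
A stochastic matrix $W\in\mathbb R^{n\times n}$ with stationary distribution $\pi$
is $\kappa$-conditioned if, for all $u,v$,
\[
\frac1{\kappa n}\le\pi_v\le\frac\kappa n
\qquad\text{and}\qquad |W^\kappa(u,v)-\pi_v|\le n^{-10}.
\]
\end{definition}

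Input matrices have rational entries of $\poly(n)$ bits, and their degrees are
unrestricted. The notation $\Otil$ hides powers of $\log\log n$. Put
\[
\Lambda(n,T)=\log n\cdot\log\log n\cdot\bigl(\log\log T+(\log\log n)^3\bigr).
\]

\begin{theorem}\label{thm:main}
Given an integer $2\le\kappa\le2^n$, a $\kappa$-conditioned matrix $W$, and
$2^{-n}\le\eps\le1/2$, one can deterministically compute numbers $\widehat\pi_v$
with
\[
|\widehat\pi_v-\pi_v|\le\eps\,\pi_v\qquad\text{for all }v
\]
in space $O(\Lambda(n,n\kappa/\eps))$.
\end{theorem}

For $\kappa\le n$, constant degree and $\eps=1/\poly(n)$, Yang's bound is
$O((\log n+\log^2\kappa)\log\log n)$. In that range \cite{Ope26} already gives
$O(\log n)$, and we do not improve on it. Our gain is for larger $\kappa$, where
the best earlier bound we know of is $O(\min\{\log(n\kappa/\eps),\log^2n\})$. For
$\eps\ge1/\kappa$, Theorem~\ref{thm:main} is asymptotically smaller whenever
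\[
\omega\bigl(\log n\,(\log\log n)^4\bigr)\le\log\kappa\le n^{o(1/\log\log n)}.
\]
For example, at $\kappa=2^{\log^an}$ with any constant $a\ge2$, the space falls
from $O(\log^2n)$ to $O(\log n\,(\log\log n)^4)$.

For walk probabilities we need no conditioning assumption.

\begin{theorem}\label{thm:walk}
Given any stochastic $n\times n$ matrix $W$, an integer $1\le t\le2^n$, and
$2^{-n}\le\eps\le1/2$, one can deterministically approximate every entry of $W^t$
to additive error $\eps$ in space $O(\Lambda(n,nt/\eps))$.
\end{theorem}

Applied to configuration graphs, this simulates bounded-error logarithmic-space
machines with running time $2^{\polylog n}$ in deterministic space
$O(\log n\,(\log\log n)^4)$. At the top of the parameter range the problem is
$\mathsf{NL}$-hard, so a bound of $o(\log n\cdot\log\log(nt/\eps))$ there would
improve Savitch's theorem.

Both theorems reduce to inverting $I-P$ for a substochastic matrix $P$ whose walk
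may survive for a very long time. We build a nonnegative preconditioner $Z$ such
that $I-Z(I-P)$ is a walk with polynomial lifetime. The construction eliminates
vertices recursively: two calls that each shrink the vertex set by a factor
$2^{\Theta(k)}$ are joined by operations on neighborhoods of size about
$2^{O(k)}$. A position in such a neighborhood takes about $k$ bits, instead of
$\log n$.

The difficulty is to find these neighborhoods. A walk trapped in a small set may
leave it with probability far below $1/\poly(n)$, and the neighborhood must
capture how it leaves. We first find lists of vertices that contain a trapped walk
with constant probability, by a second recursion that we call a \emph{cover}. We
then refine them to \emph{containers}, whose error is small relative to the
probability of leaving the trap.

\subsection{Related work}

\paragraph{General directed walks.}
Borodin, Cook and Pippenger~\cite{BCP83} simulate probabilistic logarithmic space
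in $O(\log^2n)$ space with no restriction on time. For polynomial time, Saks and
Zhou~\cite{SZ99} obtained $O(\log^{3/2}n)$, Hoza~\cite{Hoz21} saved a further
factor $\sqrt{\log\log n}$, and \cite{Ope26} reached $O(\log n)$. Our proofs
depend on that preprint only through Theorem~\ref{thm:bpl}. With \cite{SZ99} in
its place, both theorems hold with an additional $\Otil(\log^{3/2}n)$ space; see
Section~\ref{sec:inverse}.

\paragraph{Long walks and high precision.}
Richardson iteration makes the dependence on $1/\eps$ doubly
logarithmic~\cite{AKM20}. It needs an initial preconditioner, and so leaves the
dependence on the length unchanged. Cheng, Huang and Wu~\cite{CHW26} obtain
quasi-polynomial relative accuracy in uniform $\mathsf{AC}^1$, for polynomial-time
machines. The algorithms of \cite{CDST23,PP23} for long products use at least
$\log t$ space. Braverman, Rojas and Schneider~\cite{BRS15} approximate
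exponentially large matrix powers in polylogarithmic space.

\paragraph{Sources of the techniques.}
Several ideas below come from \cite{Ope26}: the identity defining our shortcuts,
the use of entry bounds to measure progress on acyclic walks, the use of the
topological order to limit walks inside small sets, and the sampling of vertices
at rates matched to the entry bounds. Setting aside vertices of large in-degree
appears, in different forms, in \cite{Ope26,Yan26}. Our evaluation with one shared
vertex register follows Reingold~\cite{Rei08} and Yang~\cite{Yan26}. The doubling
schedule resembles those of Chong and Lam~\cite{CL95} and Trifonov~\cite{Tri08}
for undirected connectivity. Preconditioning by successive Schur complements is
standard for Laplacian systems~\cite{KLP16}. The multiplicative updates in
Lemma~\ref{lem:stop} are modeled on packing algorithms such as \cite{LN93}, and
the substitution in Section~\ref{sec:walk} adapts the arcsine substitution
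of~\cite{AGGW20}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Logarithms are binary, $n$ is sufficiently large, and implied constants are
absolute. Fix
\[
\gamma=2^{-g}\quad\text{with an integer }\log n\le g\le\poly(n),\qquad
\lambda=\lceil\log g\rceil,\qquad \ell=\lceil\log\log n\rceil\le\lambda .
\]
These parameters do not change in recursive calls. Vertices of auxiliary graphs
have names of $\polylog n$ bits.

For a vector $c$ and a matrix $P$ on $V$, write $c(A)=\sum_{v\in A}c(v)$ and
$P(u,A)=\sum_{v\in A}P(u,v)$. The principal submatrix on $A$ is $P[A]$, and the
indicator vector of $A$ is $\one_A$. Inequalities are entrywise. The norm
$\norm{P}_\infty$ is the largest absolute row sum. The \emph{degree} of a matrix
is the largest number of nonzero entries in a row \emph{or a column}.

A substochastic matrix $P$ defines a walk $X_0,X_1,\ldots$ that dies at $u$ with
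probability $e_P(u)=1-P(u,V)$. We call $P$ \emph{damped} if $e_P\ge\gamma\one$,
and \emph{acyclic} if its support has no directed cycles or loops.

A \emph{list system} $N$ assigns to each $u$ a set $N(u)\ni u$. Its degree is that
of its $0/1$ matrix. We write $(N\circ N')(u)=\bigcup_{w\in N(u)}N'(w)$, and powers
refer to this composition. The list $\Gamma_P(u)$ consists of $u$ and its
out-neighbors. Finally, define
\begin{align*}
\esc_P(u,A)&=\Pr\nolimits_u[\exists t\ge0:\ X_t\in V\setminus A],\\
\leak_P(u,A,N)&=\Pr\nolimits_u[\exists t\ge1:\ X_1,\ldots,X_t\in A
\text{ and }X_t\notin N(u)].
\end{align*}
Thus a leak occurs when the walk leaves its list while still confined to $A$.
Dying counts as neither event.

\subsection{Well-Conditioned Walks}

\begin{theorem}[Acceptance-probability approximation {\cite[Section 1]{Ope26}}]
\label{thm:bpl}
Fix a randomized machine with polynomial running time and logarithmic space. Its
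acceptance probability on an input of length $m$ can be approximated to additive
error $2^{-q}$ in deterministic space $O(\log m+q)$.
\end{theorem}

In this subsection, $B$ is an explicitly given substochastic matrix of order at
most $2^x$, with entries of $2^{O(x+\lambda)}$ bits. Round its entries down to
$O(x)$ bits and apply Theorem~\ref{thm:bpl} to the machine that simulates its
walk. This approximates the entries of $B^t$, for $t\le2^{O(x)}$, to error
$2^{-O(x)}$ in space $O(x+\lambda)$. We call this a \emph{short-walk estimate}. We
also need a more accurate, one-sided version.

\begin{lemma}\label{lem:solve}
Suppose $B$ has row sums at most $1-2^{-x}$, and let $z^*$ be row $u$ of
$(I-B)^{-1}$. In space $O(x\lambda)$ one can compute a dyadic row vector $z$, with
entries of $O(g+x)$ bits, such that
\[
\one_u\le z\le z^*,\qquad z(I-B)\le\one_u,\qquad\norm{z^*-z}_1\le\gamma2^{-x}.
\]
\end{lemma}
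\begin{proof}
We first approximate $G=(I-B)^{-1}$ to error $\gamma2^{-O(x)}$. If $x\le\lambda$,
compute it exactly by determinants~\cite{Ber84}. This takes $O(x)$ rounds of
matrix arithmetic on strings of length $2^{O(\lambda)}$, each in space
$O(\lambda)$~\cite{HAB02}. If $x>\lambda$, short-walk estimates give $G_0$ such
that $R=I-G_0(I-B)$ has $\norm R_\infty\le2^{-x}$. Then $O(g)$ terms of
$G=\sum_aR^aG_0$ suffice. Repeated squaring evaluates them in $O(\lambda)$ rounds,
each in space $O(x)$.

Let $\eta=\gamma8^{-x}/2$, and compute a dyadic $y$ within $\ell_1$ distance
$\eta/2$ of $(\one_u-\eta\one)G$. Then $y(I-B)\le\one_u$. Take the entrywise
maximum $z=\max\{y,\one_u\}$. Both $y$ and $\one_u$ are at most $\one_u+zB$, so
$z(I-B)\le\one_u$. Multiplying by $G\ge0$ gives $z\le z^*$. Finally,
$\norm{z^*-z}_1\le\norm{z^*-y}_1\le\eta4^x+\eta/2\le\gamma2^{-x}$.
\end{proof}

\subsection{Local Sampling}

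Our samples need independence only among nearby vertices. A local coloring, in the
spirit of Linial~\cite{Lin92}, keeps their seeds short.

\begin{lemma}\label{lem:sample}
Consider an undirected graph of degree at most $2^x$ and powers of two
$p_v\in[2^{-x},1]$. A uniform seed of $O(x+\ell)$ bits selects each vertex $v$
with probability $p_v$, independently for any three or fewer vertices that are
pairwise within distance four. Whether $v$ is selected is computable in space
$O(x+\ell)$ from $p_v$, the seed, and the names within distance four of $v$.
\end{lemma}
\begin{proof}
Regard names as integers. The product of $v-w$ over the other vertices $w$ within
distance four has $2^{O(x+\ell)}$ bits. So the least prime $q$ not dividing it is
at most $2^{O(x+\ell)}$. Color $v$ by $(q,v\bmod q)$. Vertices within distance
four get different colors. The seed is a random polynomial of degree at most two
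over a binary field of size $2^{O(x+\ell)}$. Select $v$ if the first
$\log(1/p_v)$ bits of the value at its color are zero.
\end{proof}

\begin{lemma}\label{lem:hit}
Let $R$ contain each element of a set $D$ with probability $p$, pairwise
independently. Let $A\subseteq D$ have size $s=4/p^2$, and let
$\nu:D\to[0,\theta]$. With probability at least $1-p$,
\[
\max\{\theta\cdot\one[R\cap A\ne\varnothing],\ \nu(R)\}\ge\nu(D)/s.
\]
\end{lemma}
\begin{proof}
If $\nu(D)\le s\theta$, Chebyshev's inequality gives
$\Pr[R\cap A=\varnothing]\le1/(ps)\le p$. Otherwise it gives
$\Pr[\nu(R)<p\nu(D)/2]\le4\theta/(p\nu(D))\le p$, and $p/2\ge1/s$.
\end{proof}

\section{Covers for Acyclic Walks}\label{sec:cover}

This section and the next two give the constructions and prove their guarantees.
Every operation in them inspects a small neighborhood of one vertex.
Section~\ref{sec:implementation} turns this into a space bound.

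\subsection{Definitions and Basic Operations}

\begin{definition}[Caps and covers]
A \emph{capped walk} $(P,c)$ is an acyclic substochastic matrix $P$ with a vector
$c$ such that $P(u,v)\le c(v)$ for all $u,v$. It is \emph{$x$-bounded} if $P$ has
degree at most $2^x$ and each $c(v)$ is a power of two in $[2^{-x},1]$.

A \emph{cover} of $P$ is a list system $N$ with a vector $b\ge0$ such that
\[
\leak_P(u,A,N)\le b(A)\qquad\text{for all }u\in V,\ A\subseteq V.
\]
Its \emph{weight} is $b(V)$, and its degree is that of $N$.
\end{definition}

\begin{lemma}\label{lem:cover}
For $1\le k\le x$, the procedure $\Cover_k$ of Section~\ref{sec:assemble} maps an
$x$-bounded capped walk $(P,c)$ to a cover of weight at most $2^{-k}c(V)$ and
degree $2^{O(x+\ell)}$.
\end{lemma}

Throughout this section,
\[
s=2^{k+4},\qquad L=10s^2,\qquad K=2^{10}s^8 .
\]
When proving an upper bound on a probability that includes the term $c(A)/s$, we
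may assume $c(A)\le s$.

\begin{lemma}\label{lem:stay}
A capped walk started in $A$ makes at most $8c(A)+2$ visits in expectation before
it leaves $A$ or dies. Consequently $\Pr_u[X_1,\ldots,X_L\in A]\le c(A)/s$ for
every $u$.
\end{lemma}
\begin{proof}
Order $A$ topologically and cut it greedily into intervals, each a single vertex
or of total cap at most $1/2$. Two consecutive intervals have total cap more than
$1/2$, so there are at most $4c(A)+1$ intervals. A step stays in its interval with
probability at most $1/2$, and the walk never returns to an earlier interval. This
proves the first claim. For the second, $\Pr_u[X_1\in A]\le c(A)$. Given this
event and $c(A)\le s$, Markov's inequality bounds the probability of $L$ visits by
$10s/L=1/s$.
\end{proof}

\begin{lemma}[Perturbation]\label{lem:perturb}
Let $(P,c)$ be capped and $0\le H\le P$. Suppose $P(u,v)-H(u,v)\le c(v)/(11s^2)$
whenever $v\notin Y$. If $(N,b)$ covers $H$, then $(N,b+c/s+\one_Y)$ covers $P$.
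\end{lemma}
\begin{proof}
Assume $A\cap Y=\varnothing$ and $c(A)\le s$. Couple the two walks until the
$P$-walk uses a transition of $P-H$. In expectation the $P$-walk takes at most
$1+10s$ steps before it lands outside $A$ or dies. Each step uses a transition of
$P-H$ into $A$ with probability at most $c(A)/(11s^2)$.
\end{proof}

\begin{lemma}[Pruning]\label{lem:prune}
Let $(H,c)$ be capped with $c\ge1/K$. A cover $(N,b)$ of $H$ can be pruned to a
cover of degree $2^{O(k)}$ and weight at most $b(V)+3c(V)/s$.
\end{lemma}
\begin{proof}
Let $q_u(v)$ be the probability that the walk from $u$ reaches $v$ at a time in
$[1,L]$ without leaving $N(u)$. Use short-walk estimates to form
$N'(u)\subseteq N(u)$. It contains $u$ and all $v$ with $q_u(v)\ge1/(sK)$, and no
other $v$ with $q_u(v)<1/(2sK)$. A first leak from $N'(u)$ happens after time $L$,
or is a leak from $N(u)$, or is counted by $q_u(v)$ for a discarded $v\in A$.
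Since $|A|\le Kc(A)$,
\[
\leak_H(u,A,N')\le c(A)/s+b(A)+|A|/(sK)\le b(A)+2c(A)/s .
\]
Each list has at most $2sKL$ members besides its owner. Let $Y$ be the set of
vertices on more than $2(sK)^2L$ lists besides their own. Remove them from those
lists and add $\one_Y$ to the weight vector. This costs
$|Y|\le|V|/(sK)\le c(V)/s$.
\end{proof}

\subsection{Sampling Vertices}

Sampling lets us assume that all caps are at least $1/K$. Given an $x$-bounded
$(P,c)$, apply Lemma~\ref{lem:sample} to the support of $P$ with
$p_v=\min\{1,Kc(v)\}$. For a seed $\sigma\in\Sigma$, let $V_\sigma$ be the sample
and put
\[
\xi_v=\frac{\one[v\in V_\sigma]}{p_v},\qquad c_\sigma(v)=c(v)\xi_v,\qquad
P_\sigma(v,w)=\frac{P(v,w)\xi_w}{\max\{1,\sum_{w'}P(v,w')\xi_{w'}\}} .
\]
Let $(\widetilde P,\widetilde c)$ be the disjoint union, over \emph{all} seeds, of
the capped walks $(P_\sigma[V_\sigma],c_\sigma)$. Its vertex set is
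$\widetilde V=\{(v,\sigma):v\in V_\sigma\}$. Its caps are powers of two in
$[1/K,1]$, and $\widetilde c(\widetilde V)=|\Sigma|\,c(V)$.

\begin{lemma}[Projection]\label{lem:project}
Let $(\widetilde N,\widetilde b)$ cover $\widetilde P$. Let $N_0(u)$ consist of $u$
and the first coordinates of the members of $\widetilde N(w,\sigma)$, over all
$(w,\sigma)\in\widetilde V$ with $P(u,w)>0$. Put
$b_0(v)=\E_\sigma\widetilde b(v,\sigma)$, where $\widetilde b=0$ outside
$\widetilde V$. Then $(\Gamma_P\circ N_0,\ b_0+2c/s)$ covers $P$.
\end{lemma}
\begin{proof}
Fix $u$ and $A$ with $c(A)\le s$, and put $B=A\setminus N_0(u)$. Let $h(v)$ be the
probability that the $P$-walk from $v$ reaches $B$ without leaving $A$. Thus $h=1$
on $B$, $h=0$ outside $A$, $h=Ph$ on $A\setminus B$, and
$\leak_P(u,A,N_0)=Ph(u)$. Because $N_0$ is a union over all seeds, $h$ does not
depend on $\sigma$.

For a fixed $f:V\to[0,1]$, let $\Delta_f(v)=\sum_wP(v,w)(\xi_w-1)f(w)$. Given
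$\xi_v$, it has mean zero by three-wise independence, and its variance is at most
$\sum_{w:p_w<1}P(v,w)^2/p_w\le1/K$. Put
$\err(v)=|\Delta_h(v)|+|\Delta_{\one}(v)|$. The denominator in $P_\sigma$ removes
mass at most $|\Delta_{\one}(v)|$ from row $v$. Hence
\[
Ph(v)-P_\sigma h(v)\le\err(v),\qquad \E[\err(v)\mid\xi_v]\le2/\sqrt K .
\]

Run the $P_\sigma$-walk from $u$ until it lands outside $A\setminus B$ or dies. If
its first step goes to $w$, then $\widetilde N(w,\sigma)$ is disjoint from
$B\times\{\sigma\}$. So it ends in $B$ with probability at most
$\widetilde b(A\times\{\sigma\})$. By Lemma~\ref{lem:stay} it takes at most
$8c_\sigma(A)+3$ steps in expectation, and each lands on $v$ with probability at
most $c_\sigma(v)$. Telescoping $h$ along this walk gives
\[
Ph(u)\le\widetilde b(A\times\{\sigma\})+\err(u)
+(8c_\sigma(A)+3)\sum_{v\in A}c(v)\xi_v\err(v).
\]
At most a $1/s$ fraction of the seeds have $c_\sigma(A)>s^2$. For those, use
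$Ph(u)\le1$ instead. Averaging over the seeds yields
\[
\leak_P(u,A,N_0)\le b_0(A)+\frac1s+\frac{2+22s^3}{\sqrt K}\le b_0(A)+\frac2s .
\]
This holds for every starting vertex. Conditioning on one exact first step,
\[
\leak_P(u,A,\Gamma_P\circ N_0)\le P(u,A)\,(b_0(A)+2/s)\le b_0(A)+2c(A)/s.\qedhere
\]
\end{proof}

\subsection{From a Cover to Smaller Caps}

A cover of small weight gives a stopping rule whose endpoint is spread out. For
$k\ge2$, set
\[
m=\lceil\log^2k\rceil,\qquad\alpha=2^{\lceil(k+4)/m\rceil},\qquad r=12m .
\]
Then $\alpha^m\ge s$ and $\alpha^r\ge sK$.

\begin{lemma}[Stopping]\label{lem:stop}
Let $(H,c)$ be capped with $c\ge1/K$, let $(N,b)$ cover $H$, and put $b'=b+c/s$.
For each $u$ there is a randomized stopping time, at least one, for the walk from
$u$, such that:
\begin{itemize}
\item the probability $Q(u,v)$ of stopping at $v$ is at most $5r\alpha^2b'(v)$;
\item up to and including that time the walk stays in $M(u)$, where
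$M=(N\circ\Gamma_H)^m\circ\Gamma_H$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $u$ and put $\beta=r\alpha b'$. Give each vertex of $(N\circ\Gamma_H)(u)$ a
\emph{rate}, initially $\alpha^{-r}$. In a \emph{trial}, the walk starts at $u$,
and on arriving at a vertex it \emph{settles} there with probability equal to the
rate. If it does not settle and the vertex is outside $N(u)$, it
\emph{overflows} there. Either event ends the trial. The \emph{load} of $v$ is the
probability of settling at $v$.

Adjust the rates in $r$ rounds. In each round, compute short-walk estimates of the
loads. Freeze every unfrozen $v$ with load above $2\beta(v)$, and no unfrozen $v$
with load below $\beta(v)$. Then multiply all unfrozen rates by $\alpha$.

The initial loads are at most $\alpha^{-r}\le\beta(v)$, since the walk is acyclic.
Raising rates only lowers arrival probabilities. So every load stays at most
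$2\alpha\beta(v)$. The loads in one round sum to at most one, so the final frozen
set $A$ has $\beta(A)\le r$ and $b(A)\le1/\alpha$. Unfrozen vertices end with rate
one. An overflowing walk therefore visits only $A$ after time zero, and the
probability of overflow is at most $\leak_H(u,A,N)\le1/\alpha$.

Let $S(u,v)$ and $J(u,v)$ be the final probabilities of settling and overflowing
at $v$. After an overflow at $v$, run the trial belonging to $v$. Stop on
settling, or one ordinary step after the $m$th overflow. Then
$Q=\sum_{j<m}J^jS+J^mH$, and $\norm J_\infty\le1/\alpha\le1/2$ gives
\[
Q(u,v)\le4\alpha\beta(v)+\alpha^{-m}c(v)\le5r\alpha^2b'(v).\qedhere
\]
\end{proof}

\subsection{Assembling the Cover}\label{sec:assemble}

Let $k'$ be the least integer with $4^{k'}\ge80r\alpha^22^k$. Then
\begin{equation}\label{eq:kprime}
k'=\tfrac k2\bigl(1+O(1/\log^2k)\bigr).
\end{equation}
Fix a constant $k_0\ge2$ such that $k'\le2k/3$ for all $k>k_0$. For $k\le k_0$,
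$\Cover_k(P,c)$ returns $(\Gamma_P^L,c/s)$. For $k>k_0$ it does the following.

\begin{enumerate}
\item Form the union of samples $(\widetilde P,\widetilde c)$.
\item Round the entries of $\widetilde P$ down to multiples of
$\theta=1/(16s^2K)$. Let $Y$ be the set of columns that still have more than
$sK/\theta$ nonzero entries. Zero these columns, and call the result $H$.
\item Compute $(N_1,b_1)=\Cover_{k'}(H,\widetilde c)$.
\item Apply Lemma~\ref{lem:stop} to obtain $Q$ and $M$. Let $c'$ be
$\min\{1,5r\alpha^2(b_1+\widetilde c/s)\}$, rounded up to powers of two. From
nonnegative lower estimates of $S$ and $J$, compute $0\le\widehat Q\le Q$ with
$Q(u,v)-\widehat Q(u,v)\le c'(v)/(11s^2)$.
\item Compute $(N_2,b_2)=\Cover_{k'}(\widehat Q,c')$.
\item Prune $(N_2\circ M,\ b_2+c'/s)$ as a cover of $H$. Transfer the result to
$\widetilde P$ by Lemma~\ref{lem:perturb}, and then to $P$ by
Lemma~\ref{lem:project}.
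\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
We induct on $k$. The base case is Lemma~\ref{lem:stay}. For $k>k_0$, the input in
Step~3 is $O(k)$-bounded. So $N_1$ has degree $2^{O(k+\ell)}$, and the input in
Step~5 is $O(m(k+\ell))$-bounded. It is acyclic because the stopping times are
positive. By Lemma~\ref{lem:perturb}, $(N_2,b_2+c'/s)$ covers $Q$.

Realize the $Q$-walk by observing the $H$-walk at successive stopping times.
Suppose $X_1,\ldots,X_t\in A$ and $X_t\notin(N_2\circ M)(u)$. Let $w$ be the last
position observed by time $t$, counting the start. Then $X_t\in M(w)$, so
$w\notin N_2(u)$, and the $Q$-walk has leaked as well. Hence the pair in Step~6
covers $H$.

Since $1/s\le2^{-k'}$, we have
$c'(\widetilde V)\le20r\alpha^22^{-k'}\widetilde c(\widetilde V)$. The pair in
Step~6 thus has weight at most
\[
2\cdot2^{-k'}c'(\widetilde V)\le40r\alpha^24^{-k'}\widetilde c(\widetilde V)
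\le2^{-k-1}\widetilde c(\widetilde V).
\]
In Step~2 each row has at most $1/\theta$ nonzero entries, so
$|Y|\le|\widetilde V|/(sK)\le\widetilde c(\widetilde V)/s$. Pruning, perturbation
and projection therefore increase the ratio of weight to total cap by at most
$(3+2+2)/s\le2^{-k-1}$.

Pruning resets the degree to $2^{O(k)}$, regardless of the recursive calls.
Projection multiplies it by $2^{O(x+\ell)}$.
\end{proof}

\section{Containers}\label{sec:container}

We now allow cycles, and replace the additive guarantee of a cover by a relative
one.

\begin{lemma}[Containers]\label{lem:container}
Let $s=2^x$ with $1\le x=O(\log n)$. Let $P$ be a substochastic matrix on $F$ with
degree at most $s$ and row sums at most $1-1/s$. The construction below gives a set
$Y$ with $|Y|\le|F|/s$ and a list system $N$ of degree $2^{O(x+\ell)}$ such that
\[
\leak_P(u,A,N)\le\tfrac12\esc_P(u,A)+\gamma
\qquad\text{whenever }u\in A\subseteq F\setminus Y\text{ and }|A|\le s .
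\]
\end{lemma}

\subsection{The Construction}

Add a clock to the walk, obtaining an acyclic walk on $F\times\{0,\ldots,4s\}$,
and give every vertex cap one. Lemma~\ref{lem:cover} with $k=O(x)$ gives a cover
$(N',b)$ of weight at most $|F|/(8s^2)$. Put into $Y$ all $v$ with
$\sum_tb(v,t)>1/(4s)$. There are at most $|F|/(2s)$ of them. Let $N_0(u)$ be the
projection of $N'(u,0)$ to $F$. The walk survives $4s$ steps with probability at
most $e^{-4}$. So for every $A$ as in the lemma and every $w$,
\begin{equation}\label{eq:half}
\leak_P(w,A,N_0)\le\tfrac14+e^{-4}\le\tfrac12 .
\end{equation}

Let $E(w,v)$ be the probability that the walk from $w$ first leaves $N_0(w)$ by
stepping to $v$. In this section, set
\[
L=\min\{7s,g+1\},\qquad\eta=\frac1{4L^2},\qquad D=s+s/\eta .
\]
Lemma~\ref{lem:solve}, applied to each $P[N_0(w)]$, gives $0\le\widehat E\le E$
with $\norm{E-\widehat E}_\infty\le\eta\gamma$.

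To \emph{cut} a matrix, first keep only the $D$ largest entries of each row. Then
zero every column with more than $2sLD$ nonzero entries, and add its index to $Y$.
Define
\[
H_1=\operatorname{cut}(\widehat E),\qquad
H_t=\operatorname{cut}(H_{\lfloor t/2\rfloor}H_{\lceil t/2\rceil})
\quad(2\le t\le L).
\]
Let $S(u)=\bigcup_{t\le L}\Gamma_{H_t}(u)$, and return $N=S\circ N_0$. Each cut
adds at most $|F|/(2sL)$ vertices to $Y$, and $S$ has degree $2^{O(x)}$. This gives
the stated size and degree bounds.

\subsection{Analysis of the Leak Probability}

\begin{proof}[Proof of Lemma~\ref{lem:container}]
Fix $u$ and $A$. Let $B\le E[A]$ be the part of $E$ contributed by paths that lie
entirely in $A$. By \eqref{eq:half}, $\norm B_\infty\le1/2$. Let $q$ be the
probability that the $B$-walk from $u$ reaches $A\setminus S(u)$. If the $P$-walk
leaks from $N(u)$, its last position observed at the successive exit times lies
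outside $S(u)$. Therefore $\leak_P(u,A,N)\le q$.

\medskip\noindent\textbf{Long paths.}
Write $q=q_{\le L}+q_{>L}$ according to the first hitting time. If $L=g+1$, then
$q_{>L}\le2^{-L}=\gamma/2$.

If $L=7s$, multiply the probability of each hitting path of length $t$ by
$(3/2)^t$. Loop erasure decomposes the path into a simple hitting path, of fewer
than $s$ steps, and one closed walk at each of its nonfinal vertices. The closed
walks at a vertex have total new weight at most $\sum_t(3/4)^t=4$. The simple
hitting paths have total probability at most $q$. So the new weights sum to at most
$6^sq$, and $q_{>L}\le(2/3)^{7s}6^sq\le q/2$. In both cases,
\begin{equation}\label{eq:short}
q\le2q_{\le L}+\gamma/2 .
\end{equation}

\noindent\textbf{Short paths.}
Put $h=\esc_P(\cdot,A)$, which equals one outside $A$. We have $Ph\le h$, and hence
$Eh\le h$ by optional stopping. The matrix that is cut to form $H_t$ is at most
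$E^t$, so its row $w$ has mass at most $h(w)$ outside $A$. If this row loses an
entry in the first stage of the cut, then at least $D-s$ entries outside $A$ are at
least as large. Its total loss inside $A$ is thus at most $sh(w)/(D-s)=\eta h(w)$.
The second stage does not affect columns in $A$.

Let $R_t$ be the entrywise positive part of $B^t-H_t[A]$. We claim that, on $A$,
\[
R_t\one\le(2t-1)\,\eta\,(h+\gamma\one).
\]
For $t=1$ this follows from the accuracy of $\widehat E$ and the loss in one cut.
For $t\ge2$, let $a=\lfloor t/2\rfloor$ and $a'=\lceil t/2\rceil$. Since
$0\le B^a-R_a\le H_a[A]$, and likewise for $a'$,
\[
(H_aH_{a'})[A]\ge(B^a-R_a)(B^{a'}-R_{a'})\ge B^t-R_aB^{a'}-B^aR_{a'} .
\]
Thus $R_t\one\le R_a\one+B^aR_{a'}\one+\eta h$. The claim follows by induction,
using $Bh\le h$ and $B\one\le\one$.

Row $u$ of $H_t$ vanishes outside $S(u)$, so
\[
q_{\le L}\le\sum_{t=1}^LR_t\one(u)\le L^2\eta\,(h(u)+\gamma)=\frac{h(u)+\gamma}4 .
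\]
With \eqref{eq:short}, this gives $q\le h(u)/2+\gamma$.
\end{proof}

\section{The Elimination Recursion}\label{sec:elim}

This section builds the preconditioner. All walk matrices in it are damped.

\subsection{Definitions and Invariants}

\begin{definition}
Let $P$ be a damped matrix on $V$.
\begin{itemize}
\item A \emph{shortcut} for $P$ is a matrix $Z\ge I$ such that $P^Z:=I-Z(I-P)$ is
nonnegative.
\item A \emph{$\tau$-escape} for $P$ is a pair $(Z,X)$, where $Z$ is a shortcut,
$X\subseteq V$, and
\[
P^Z(u,V\setminus X)\le1-1/\tau\qquad\text{for all }u\notin X.
\]
\item For $M\ge1$, an \emph{$M$-restriction} of $P$ is a matrix $H$ on a set
$V'\subseteq V$ with $0\le H\le P[V']$ and $e_H\le Me_{P[V']}$. It \emph{omits}
$V\setminus V'$.
\end{itemize}
\end{definition}

Restrictions are damped. Since $e_{P^Z}=Ze_P$, the matrix $P^Z$ is damped too, and
$\norm Z_\infty\le1/\gamma$. Our goal is a $\poly(n)$-escape with $X=\varnothing$.
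The next lemma gives three ways to reduce one such problem to another.

\begin{lemma}\label{lem:reduce}
Let $P$ be a damped matrix on $V$.
\begin{enumerate}
\item If $Z_0$ is a shortcut for $P$ and $(Z,X)$ is a $\tau$-escape for $P^{Z_0}$,
then $(ZZ_0,X)$ is a $\tau$-escape for $P$.
\item If $H$ is an $M$-restriction of $P$ omitting $Y$ and $(Z,X)$ is a
$\tau$-escape for $H$, then $(Z\oplus I_Y,X\cup Y)$ is an $M\tau$-escape for $P$.
\item If $V=F\sqcup U$ and $P[F]=0$, then $S=P_{UU}+P_{UF}P_{FU}$ is damped. A
$\tau$-escape $(Z,X)$ for $S$ gives a $\tau$-escape $(Z',X)$ for $P$, with $Z'$
defined by \eqref{eq:lift}.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part is the identity $(P^{Z_0})^Z=P^{ZZ_0}$.

For the second, put $V'=V\setminus Y$ and $P'=P[V']$. Then
$P'^Z=H^Z+Z(P'-H)\ge H^Z$, and the other blocks of $P^{Z\oplus I}$ are nonnegative
as well. For $u\in V'\setminus X$,
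\[
1-P'^Z(u,V'\setminus X)=Ze_{P'}(u)+P'^Z(u,X)
\ge\frac{Ze_H(u)+H^Z(u,X)}M\ge\frac1{M\tau}.
\]

For the third, $e_S=e_P|_U+P_{UF}\,e_P|_F\ge\gamma\one$. Let $C$ be $P_{FU}$ with
the columns in $X$ zeroed. With blocks ordered as $F,U$, define $Z'$ and multiply
out:
\begin{equation}\label{eq:lift}
Z'=\begin{pmatrix}I+CZP_{UF}&CZ\\ ZP_{UF}&Z\end{pmatrix},\qquad
P^{Z'}=\begin{pmatrix}0&P_{FU}-C+CS^Z\\0&S^Z\end{pmatrix}.
\end{equation}
The matrix $P_{FU}-C$ is supported on columns in $X$. Each row of $CS^Z$ combines
rows of $S^Z$ indexed outside $X$, with total weight at most one. The escape
inequality follows.
\end{proof}

\subsection{Sparsifying and Clearing}

Let $p\le1/2$ be a power of two and put $s=4/p^2$. Each of the next two operations
takes one seed for Lemma~\ref{lem:sample}. The seed affects only the guarantee on
the number of omitted vertices.

\begin{lemma}[Sparsifying]\label{lem:sparsify}
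From a damped $P$ on $V$ and any seed, we obtain a $2s$-restriction of degree at
most $s/p$ whose entries are multiples of $\gamma/s$. For some seed it omits at
most $3p|V|$ vertices.
\end{lemma}
\begin{proof}
Keep the $s$ largest entries of each row, and round them down to multiples of
$\gamma/s$. Let $\nu_u$ consist of the other entries of row $u$. Sample a set $R$
at rate $p$. Omit $R$, every $u$ with $\nu_u(V)>sP(u,R)$, and every vertex whose
column has more than $s/p$ nonzero kept entries. Each of these three sets has
expected size at most $p|V|$, the second by Lemma~\ref{lem:hit}. Let $V'$ be the
remaining set and $H$ the kept matrix on it. For $u\in V'$,
\[
e_H(u)\le e_{P[V']}(u)+sP(u,R)+\gamma\le(s+2)\,e_{P[V']}(u).\qedhere
\]
\end{proof}

The second operation removes all transitions inside a set that the walk leaves
quickly.

\begin{lemma}[Clearing]\label{lem:clear}
Let $H$ be a damped matrix on $V$ of degree at most $2^x$, where
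$s\le2^x\le\poly(n)$. Suppose $H[F]$ has row sums at most $1-2^{-x}$. For any seed,
we obtain a set $Y\subseteq F$, a shortcut $Z$ for $H[V\setminus Y]$, and a
$12s$-restriction $H'$ of $H[V\setminus Y]^Z$ with no nonzero entry in $F\times F$.
Both $Z$ and $H'$ have degree $2^{O(x+\ell)}$. For some seed, at most $3p|V|$
vertices of $V$ are missing from $H'$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:container} to $H[F]$ with parameter $2^x$, obtaining $Y_0$ and
$N$. Sample $R\subseteq F$ at rate $p$, using the graph formed by $H$ and $N$. Put
$Y=Y_0\cup R$. For $u\in F\setminus Y$, let row $u$ of $Z$ be the vector of
Lemma~\ref{lem:solve} for $H[N(u)\setminus Y]$. The other rows are those of the
identity. The inequalities $z\ge\one_u$ and $z(I-B)\le\one_u$ in that lemma show
that $Z$ is a shortcut.

Write $Q=H[V\setminus Y]^Z$. Omit every $u\in F\setminus Y$ that violates
\begin{equation}\label{eq:test}
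Q(u,F\setminus Y)\le11s\,e_Q(u),
\end{equation}
and zero the remaining entries in $F\times F$. The result $H'$ is a
$12s$-restriction of $Q$, and the degree bounds follow from those of $N$ and $H$.
We have $|Y_0|\le p|V|$ and $\E|R|\le p|V|$. It remains to show that each
$u\in F\setminus Y_0$ is omitted by this test with probability at most $p$.

Run the $H[F]$-walk from $u$. Let $T$ be its first time outside $N(u)$, with
$T=\infty$ if it dies first. Let $\hit(J)$ be the probability that it visits $J$ at
a time at most $T$. Among the vertices of $D=(N\circ\Gamma_{H[F]})(u)$, let
$A_0\ni u$ consist of $s$ vertices with the largest values of $\hit(\{v\})$. If
$|D|<s$, take $A_0=D$.

We claim that with probability at least $1-p$,
\begin{equation}\label{eq:hitR}
\hit(F\setminus A_0)\le s\hit(R).
\end{equation}
The left side is zero if $A_0=D$. Otherwise, let
$\theta=\min_{v\in A_0}\hit(\{v\})$. Let $\nu(v)$ be the probability that $v$ is the
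first vertex visited outside $A_0$ and is visited by time $T$. Then $\nu\le\theta$
and $\nu(D)=\hit(F\setminus A_0)$. Also $\hit(R)\ge\nu(R)$, and
$\hit(R)\ge\theta$ if $R$ meets $A_0$. So Lemma~\ref{lem:hit} gives
\eqref{eq:hitR}.

Assume \eqref{eq:hitR} and $u\notin R$. Put $A=A_0\setminus Y_0$, $a=\hit(Y)$, and
$w=\hit(F\setminus A)$, so that $w\le(s+1)a$. Let
$\delta=\leak_{H[F]}(u,A,N)$. Both $\esc_{H[F]}(u,A)$ and $\Pr[T<\infty]$ are at
most $w+\delta$. The container guarantee gives $\delta\le(w+\delta)/2+\gamma$, and
hence
\[
\Pr[T<\infty]\le2w+2\gamma\le2(s+1)a+2\gamma .
\]

If row $u$ of $Z$ were the exact vector $z^*$, then row $u$ of $Q$ would be the
exit distribution of the $H$-walk from $N(u)\setminus Y$, restricted to
$V\setminus Y$. This has mass at most $\Pr[T<\infty]$ on $F\setminus Y$ and total
mass at most $1-a$. The actual row differs from it by at most $\gamma$ in
$\ell_1$. Thus $e_Q(u)\ge\max\{a-\gamma,\gamma\}\ge a/2$, and
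\[
Q(u,F\setminus Y)\le2(s+1)a+3\gamma\le(4s+7)\,e_Q(u).
\]
This implies \eqref{eq:test}.
\end{proof}

\subsection{Assembling the Preconditioner}

\begin{lemma}\label{lem:escape}
Let $f_i=(13/14)^{(2^i+1)/2}$, where $i\ge0$ and $2^i=O(\log n)$. For every damped
$P$ on $V$ and every choice of seeds, the procedure $\Escape_i$ below returns a
$\tau_i$-escape $(Z,X)$ with
\[
\log\tau_i=O(2^i),\qquad\log\deg Z=O(2^i\ell).
\]
For some choice of seeds, $|X|\le f_i|V|$.
\end{lemma}
\begin{proof}
For $i=0$, let $Z$ be diagonal with entries $\lfloor1/(1-P(u,u))\rfloor$. It is a
shortcut, and $P^Z(u,u)\le1/2$. Sample $R$ at rate $1/2$. Let $X$ consist of $R$ and
all $u$ with $P^Z(u,V\setminus R)>7/8$. This is an $8$-escape. Given $u\notin R$,
the expectation of $P^Z(u,V\setminus R)$ is at most $3/4$. By Markov's inequality,
$\Pr[u\in X]\le\frac12+\frac12\cdot\frac67=f_0$.

For $i\ge1$, set $p=2^{-2^i-9}$ and $s=4/p^2$, and do the following.
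\begin{enumerate}
\item Sparsify $P$ to $H_1$.
\item Compute $(Z_1,U)=\Escape_{i-1}(H_1)$.
\item Sparsify $H_1^{Z_1}$ to $H_2$, and let $F$ be the set of its vertices outside
$U$. The row sums of $H_2[F]$ are at most $1-1/\tau_{i-1}$.
\item Clear $F$ with $x=\lceil\log\max\{s/p,\tau_{i-1}\}\rceil=O(2^i)$, obtaining a
shortcut $Z_2$ and a matrix $H_3$.
\item Form the matrix $S$ of Lemma~\ref{lem:reduce}(3) for $H_3$, and compute
$\Escape_{i-1}(S)$.
\item Lift the result by \eqref{eq:lift} to an escape $(Z_3,X_3)$ for $H_3$. Return
$Z=Z_3Z_2Z_1$, with each factor extended by the identity. Let $X$ consist of $X_3$
and all vertices omitted in Steps 1, 3 and~4.
\end{enumerate}
Apply Lemma~\ref{lem:reduce} to these reductions in reverse order, noting that a
principal submatrix is a $1$-restriction. We get a $\tau_i$-escape with
$\tau_i=48s^3\tau_{i-1}$, so $\log\tau_i=O(2^i)$. The logarithm $d_i$ of the degree
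bound satisfies $d_0=0$ and $d_i\le2d_{i-1}+O(2^i+\ell)$. Hence
$d_i=O(2^i(i+\ell))=O(2^i\ell)$.

The input of each step is determined by the earlier seeds, so good seeds can be
chosen one after another. The vertex set of $S$ lies in $U$. Since
$f_{i-1}^2\le0.97f_i$ and $f_i\ge2^{-2^i}$, this choice gives
$|X|\le(f_{i-1}^2+9p)|V|\le f_i|V|$.
\end{proof}

\section{Low-Space Implementation}\label{sec:implementation}

No intermediate matrix is stored. We show that its entries can be recomputed while
keeping only one full vertex name.

\subsection{Recursive Evaluation}

Represent sets and vectors by diagonal matrices, and list systems by $0/1$
matrices. A \emph{program} is a sequence of steps, each defining some matrices from
the input and from earlier matrices. Entries have $2^{O(\lambda)}$ bits. The
\emph{graph of a step} is the undirected union of the supports of the matrices it
reads. If the step creates or projects labeled copies $(v,a)$, the graph also has
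the edges between $v$ and $(v,a)$.

\begin{definition}[Local step]
Let a step have a graph of degree $\Delta$. It is \emph{local with cost}
$y\ge\lambda$ if there is a radius $\rho\ge1$ with $\rho\log(\Delta+2)\le y$ for
which the following holds. Row $u$ of each output is supported in the ball of
radius $\rho$ around $u$, and is computable in space $O(y)$ from the step's seed and
an explicit listing of the names and entries in that ball.
\end{definition}

\begin{lemma}\label{lem:local}
Consider a program of $\polylog n$ local steps on an $n\times n$ input. Suppose
that the description of each step is computable from its index in space
$O(\log n)$, and that names have at most $a\ge\log n$ bits. Given the seeds, any
output entry is computable in space $O(a+\sum_jy_j)$, where $y_j$ are the costs of
the steps.
\end{lemma}
\begin{proof}
All calls share one register, which holds a name $u$. Order the nonzero entries of
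each row and column by name. We implement two kinds of call for every matrix.
\begin{itemize}
\item A \emph{query} reports whether row or column $u$ has an $i$th nonzero entry,
and returns a requested bit of that entry. It restores the register.
\item A \emph{move} replaces $u$ by the other endpoint of that entry. It returns
the position of the same entry at the new endpoint, so that the move can be undone.
\end{itemize}
For the input matrix, both take space $O(\log n)$. Along a copy edge, a move
appends or removes a label.

Suppose both calls exist for all steps before a step of cost $y$ and radius $\rho$.
A path of length at most $3\rho$ from $u$ is described by $O(y)$ bits. Consider the
string that lists all such paths, with the name and the incident entries at the end
of each. It has length $2^{O(y)}$. To read one of its bits, follow the path while
saving the return positions, read one bit of the register or make one query, and
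walk back. This uses $O(y)$ private bits. Paths with the same endpoint are
recognized by comparing names one bit at a time.

This string serves as a read-only input. From it we compute, in space $O(y)$, the
sorted ball and hence the output rows of any vertex within distance $2\rho$. These
rows determine every column within distance $\rho$. This implements queries. For a
move, first compute a path to the target and the return position. Then follow the
path, discarding the return positions of its individual edges.

A step calls only earlier steps, so it has at most one active frame. The private
spaces therefore add. The register and the scratch space for computing descriptions
are counted once.
\end{proof}

\subsection{Space Accounting}

We unfold the recursions into programs, with all ties broken by name. The cost of a
program is the sum of the costs of its steps. A constant number of sums, products,
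degree tests, row truncations or samplings, on matrices of degree $2^y$, costs
$O(y+\lambda)$.

\begin{lemma}\label{lem:cost}
Let $k,2^i=O(\log n)$ and $x\le\polylog n$, and let the inputs be dyadic.
\begin{enumerate}
\item $\Cover_k$ costs $O(x+k(\lambda+\ell^3))$ on an $x$-bounded input.
\item The construction of Lemma~\ref{lem:container} costs
$O(x(\lambda+\ell^3)+\ell\lambda)$.
\item $\Escape_i$ costs $O(x+2^i\ell(\lambda+\ell^3))$ on an input of degree $2^x$.
The total length of its seeds obeys the same bound.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Covers.}
The base case, Steps 1 and 2, and the projection cost $O(x+\lambda)$. We charge
this amount to the caller. In Lemma~\ref{lem:stop}, the rates for $u$ come from
$r=O(m)$ successive rounds of short-walk estimates on $2^{O(k+\ell)}$ vertices.
Composing these rounds costs $O(m(k+\lambda))$. Forming $\widehat Q$ and $M$ needs
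radius $O(m)$ in a graph of degree $2^{O(k+\ell)}$. Pruning needs short-walk
estimates on $2^{O(m(k+\ell))}$ vertices. These steps, and the charges of the two
recursive calls, also cost $O(m(k+\lambda))$. Each recursive call is made once, on
the union of all samples. So the remaining cost satisfies
\[
T(k)\le2T(k')+O\bigl((k+\lambda)\log^2k\bigr).
\]
Let $k^{(j)}$ be the parameter at depth $j$. These parameters decrease
geometrically, so $\sum_j1/\log^2k^{(j)}=O(1)$ over the internal levels. By
\eqref{eq:kprime}, $2^jk^{(j)}=O(k)$. Therefore
\[
T(k)=O(k)\sum_j\Bigl(1+\frac\lambda{k^{(j)}}\Bigr)\log^2k^{(j)}
=O(k\ell^3+k\lambda).
\]

\textbf{Containers.}
The cover costs $O(x(\lambda+\ell^3))$. Computing $\widehat E$ by
Lemma~\ref{lem:solve} costs $O((x+\ell)\lambda)$. All $H_t$ with
$2^{j-1}<t\le2^j$ are computed in one step of cost $O(x+\lambda)$, because the union
of the earlier $H_t$ has degree $2^{O(x)}$. There are
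$O(\log L)=O(\min\{x,\lambda\})$ such steps, for a total of $O(x\lambda)$.

\textbf{Escapes.}
The base case or the first sparsification costs $O(x+2^i+\lambda)$, and we again
charge it to the caller. Clearing uses one container construction and
Lemma~\ref{lem:solve} on $2^{O(2^i+\ell)}$ vertices. All other operations are on
matrices of degree $2^{O(2^i\ell)}$. As $\ell\le\lambda$, the remaining cost
satisfies
\[
C_i\le2C_{i-1}+O\bigl(2^i(\lambda+\ell^3)+\ell\lambda\bigr).
\]
Since $i=O(\ell)$, this gives $C_i=O(2^i\ell(\lambda+\ell^3))$. The length of each
seed is at most a constant times the cost of its step.

\textbf{Lengths of names and entries.}
A name consists of an original vertex, at most one clock value, and one seed for
each enclosing call to $\Cover$. Their total length is
$O(\log n+\sum_j(k^{(j)}+\ell)\log^2k^{(j)})=O(\ell^2\log n)$. After the rounding in
Step~2 of $\Cover$, all its numbers have $\polylog n$ bits. The entries of $H_t$ in
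Section~\ref{sec:container} are sums of products of at most $g+1$ entries of
$\widehat E$. In $\Escape_i$, sparsifying resets the entry length to $O(g)$. The
entry length of the returned $Z$ thus obeys $b_i\le2b_{i-1}+O(g)$, so it is
$O(g\log n)$. Hence all entries have $2^{O(\lambda)}$ bits.
\end{proof}

\section{Wrapping Up: Proofs of the Main Results}\label{sec:wrap}

\subsection{Inverting a Damped Walk}\label{sec:inverse}

\begin{theorem}\label{thm:inverse}
Let $\gamma=2^{-g}$ with $\log n\le g\le\poly(n)$. Given a nonnegative $n\times n$
matrix $P$ with row sums at most $1-\gamma$, one can deterministically approximate
the entries of $(I-P)^{-1}$ to error $\gamma$ in space $O(\Lambda(n,1/\gamma))$.
\end{theorem}
\begin{proof}
Round the entries of $P$ down to multiples of $\gamma^5$. This changes the inverse
by at most $\gamma^{-2}\cdot n\gamma^5\le\gamma^2$. Choose $i$ with $f_in<1$ and
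$2^i=O(\log n)$. Enumerate the seeds of $\Escape_i(P)$ until the returned set $X$ is
empty. Such seeds exist by Lemma~\ref{lem:escape}. By Lemmas~\ref{lem:local}
and~\ref{lem:cost}, storing the seeds, testing $X$, and computing entries of $Z$
take space $O(\log n\cdot\ell(\lambda+\ell^3))$.

Now $P^Z$ has row sums at most $1-1/\tau_i$ with $\tau_i=\poly(n)$, and
\[
(I-P)^{-1}=(I-P^Z)^{-1}Z .
\]
Apply Lemma~\ref{lem:solve} to $P^Z$, with $x=O(\log n)$ and with $\gamma^3$ in place
of $\gamma$. This takes $O(\lambda\log n)$ further space. Since
$\norm Z_\infty\le1/\gamma$, it adds error at most $\gamma^2$.
\end{proof}

If \cite{SZ99} replaces Theorem~\ref{thm:bpl}, a short-walk estimate on $2^y$
vertices needs $O(y^{3/2})$ additional space. This adds $\Otil(k^{3/2})$ to the
recurrence for $T(k)$, and $\Otil(2^{3i/2})$ to that for $C_i$. The total increase
is $\Otil(\log^{3/2}n)$, as stated in the introduction.

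\subsection{Approximating the Stationary Distribution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Pi$ be the matrix with all rows equal to $\pi$, and put $\Delta_t=W^t-\Pi$.
Then $\norm{\Delta_t}_\infty\le2$, $\norm{\Delta_\kappa}_\infty\le n^{-9}\le1/2$, and
$\Delta_{t+\kappa}=\Delta_\kappa\Delta_t$. Hence
$\sum_t\norm{\Delta_t}_\infty\le4\kappa$, and
\[
\bigl\lVert\gamma\,(I-(1-\gamma)W)^{-1}-\Pi\bigr\rVert_\infty
=\Bigl\lVert\gamma\sum_{t\ge0}(1-\gamma)^t\Delta_t\Bigr\rVert_\infty
\le4\gamma\kappa .
\]
Let $\gamma$ be the largest power of two not exceeding $\eps/(5\kappa^2n)$. Apply
Theorem~\ref{thm:inverse} to $(1-\gamma)W$, and output $\gamma$ times the first row.
The error at $v$ is at most $5\gamma\kappa\le\eps/(\kappa n)\le\eps\pi_v$.
\end{proof}

\subsection{Approximating Random-Walk Probabilities}\label{sec:walk}

An exact clock would multiply the number of vertices by $t$. We instead approximate
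$W^t$ by a combination of walks of random length, each of which needs only a
polynomial-size clock. We use the theorem of Dmitriev and Dynkin~\cite{DD46}: every
eigenvalue $\mu$ of a stochastic matrix of order $n\ge3$ satisfies
\begin{equation}\label{eq:dd}
|\operatorname{Im}\mu|\le\cot(\pi/n)\,(1-\operatorname{Re}\mu)
\le\tfrac n3(1-\operatorname{Re}\mu).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Let $d=C\,(n\lceil\log(3t)\rceil+\lceil\log(1/\eps)\rceil)$ for a large integer
constant $C$. Put $b=100nd$ and $m=b^2$. All three are at most $\poly(n)$.

If $t\le60n^2m$, add an exact clock. The entries of $W^t$ are then entries of
$(I-P)^{-1}$ for an acyclic $P$ of order $\poly(n)$. Multiplying $P$ by $1-\gamma$
changes them by at most $\gamma t$, so Theorem~\ref{thm:inverse} applies with
$\gamma=\eps/\poly(n)$. From now on, assume $t>60n^2m$.

\medskip\noindent\textbf{Approximating $z^t$ near one.}
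Define
\[
R(z)=\frac1{1+(t/m)(1-z)},\qquad
G(w)=e^{mw}\Bigl(1-\frac mt(e^w-1)\Bigr)^t .
\]
If $R(z)=e^{-w}$, then $z^t=R(z)^mG(w)$. For $|w|\le4/b$ we have
$|\ln G(w)|=O(m|w|^2)=O(1)$. By Cauchy's estimates, the Taylor coefficients of $G$
satisfy $\sum_a|G_a|(2/b)^a=O(1)$. The absolute values of the Taylor coefficients of
$\arsinh y$ sum to $\pi/2<2$. Therefore
\[
G\bigl(\arsinh(y)/b\bigr)=\sum_{a\ge0}p_ay^a
\qquad\text{with}\qquad\sum_a|p_a|=O(1).
\]
Truncate this series and substitute $y=\sinh(bw)$. As $db\le m/2$, we obtain
\[
r(z):=R(z)^m\sum_{a\le d}p_a\Bigl(\frac{R(z)^{-b}-R(z)^b}2\Bigr)^a
=\sum_{j=m/2}^{3m/2}r_jR(z)^j,\qquad\sum_j|r_j|=O(1).
\]
For $|z|\le1+1/t$, this function has three properties.
\begin{enumerate}
\item[(a)] If $|1-z|\le11nd/t$, then $|r(z)-z^t|=O(2^{-d})$. Indeed, for the
principal value of $w$ we have $|bw|\le1/4$ and $|y|\le1/2$, while
$|R(z)|^m\le(1-1/m)^{-m}\le4$.
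\item[(b)] If $|z|\le1-4d/t$, then $|R(z)|^{m/2}\le(1+4d/m)^{-m/2}\le2^{-d}$. So
both $r(z)$ and $z^t$ are $O(2^{-d})$.
\item[(c)] If $|1-z|\ge3m/t$, then $|R(z)|\le1/2$, so $r(z)=O(2^{-d})$.
\end{enumerate}

\noindent\textbf{Approximating $z^t$ near the spectrum.}
Let $\Omega$ be the set of roots of unity of order at most $7n$, and put
\[
\varphi(z)=z^t-\sum_{\omega\in\Omega}\omega^t\,r(z/\omega).
\]
We claim that $\varphi(z)=O(n^22^{-d})$ whenever $z$ is within $1/t$ of an eigenvalue
$\mu$ of $W$. If $|z|\le1-4d/t$, this follows from (b).

Otherwise $\mu=(1-\eta)e^{\mathrm i\theta}$ with $0\le\eta\le5d/t$. Dirichlet's
approximation theorem gives integers $1\le q\le7n$ and $a$ such that
$\psi=q\theta-2\pi a$ has $|\psi|\le1/n$. Apply \eqref{eq:dd} to the eigenvalue
$\mu^q$ of $W^q$, whose modulus is at least $1-q\eta\ge0.9$. This gives
\[
|\psi|/2\le\tfrac n3\,(q\eta+\psi^2/2),\qquad\text{and hence}\qquad|\psi|\le nq\eta .
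\]
So $\omega=e^{2\pi\mathrm ia/q}$ satisfies $|z-\omega|\le(n+1)\eta+1/t\le11nd/t$, and
(a) applies to $z/\omega$. Distinct points of $\Omega$ are at least $1/(13n^2)$
apart, so (c) applies to every other term. This proves the claim.

The function $\varphi$ is analytic for $|z|<1+m/t$. Express $\varphi(W)$ by Cauchy's
formula over the boundary of the union of the disks of radius $1/t$ around the
eigenvalues. On this boundary, $|\det(zI-W)|\ge t^{-n}$ and every cofactor has
modulus at most $3^n$. So each entry of $\varphi(W)$ is $O(n^3(3t)^n2^{-d})$, which
is at most $\eps/2$ for large $C$.

\medskip\noindent\textbf{Evaluation.}
It remains to compute $\sum_{\omega,j}\omega^tr_jR(W/\omega)^j$ to error $\eps/2$. The
$r_j$ are rational and arise from composing power series truncated at degree $d$.
They and the roots of unity can be computed to $\poly(n)$ bits in space $O(\log n)$,
using iterated sums, iterated products and division~\cite{HAB02}.

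Fix $j$ and a root $\omega$ of order $q$. Consider the following walk on
$V\times\{0,\ldots,j\}\times\mathbb Z_q$. With probability $t/(t+m)$ it takes a step
of $W$ and increments the last coordinate. Otherwise it increments the middle
coordinate. It dies one step after the middle coordinate reaches $j$. The number of
$W$-steps it takes has probability generating function $R(z)^j$. Consequently,
\[
R(W/\omega)^j(u,v)=\sum_{a\in\mathbb Z_q}\omega^{-a}\,
\Pr\nolimits_{(u,0,0)}[\text{the walk visits }(v,j,a)].
\]
These probabilities are entries of $(I-P)^{-1}$ for the matrix $P$ of this walk,
which has order $\poly(n)$. The expected lifetime is $O(t)$, so multiplying $P$ by
$1-\gamma$ changes them by $O(\gamma t)$. Theorem~\ref{thm:inverse} with
$\gamma=\eps/(t\poly(n))$ now gives the required accuracy in space
$O(\Lambda(n,nt/\eps))$.
\end{proof}

\end{document}
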